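\documentclass[aps,onecolumn,groupedaddress]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\cN}{{\cal N}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cV}{{\cal V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{Existence of the supersolid phase of hardcore bosons on the
triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hardcore bosons on the triangular lattice, with nearest-neighbor
hopping $t$ and repulsion $V$ only, have supersolid ground states in an open
region of the phase diagram. For $\mu=3V-(3-\nu)t$ and
$(t/V)^{1/5}\le\nu\le\nu_0$, every ground state has solid order of the
$(2m,-m',-m')$ type and an excess density of order $\nu\ln(1/\nu)$. Its
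condensate density is at least a fixed fraction of this excess, uniformly in
the volume. Particle-hole symmetry gives the supersolid with the opposite sign
of $m$.
\end{abstract}

\maketitle

The question of whether a crystal can hold a Bose condensate goes back to
Penrose and Onsager \cite{PO}. Andreev and Lifshitz \cite{AL} proposed a
mechanism: point defects present in the ground state delocalize and condense.
The idea is now used to interpret experiments on triangular magnets
\cite{Xiang}. Deriving it from a Hamiltonian is difficult. One has to show that
the defects do not collect into droplets or domain walls, and then that they
condense at fixed density in an arbitrarily large sample.

The standard model for this problem is
\begin{equation}
H=-t\sum_{\av{ij}}(\hat b_i^\dagger\hat b_j+{\rm h.c.})
+V\sum_{\av{ij}}\hat n_i\hat n_j-\mu\sum_i\hat n_i ,\qquad t,V>0,
\label{H}
\end{equation}
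for hardcore bosons on the triangular lattice. It is equivalent to a spin-1/2
XXZ magnet with ferromagnetic transverse exchange in the field $\mu-3V$. We
number the sublattices 1, 2, 3 and work in a hexagon $\Lambda$ of side $L$,
with $N$ sites, centered on sublattice 1. Outside $\Lambda$, sublattice 1 is
filled with immobile particles and the other two are empty. This selects one of
the three crystals of density $1/3$ and preserves the U(1) symmetry. A ground
state minimizes $H$ over all particle numbers.

A supersolid in (\ref{H}) was predicted by mean-field and spin-wave theory
\cite{Murthy} and found by Monte Carlo simulation \cite{Bon,WT,HD,Melko}.
Boninsegni and Prokof'ev \cite{BP} concluded from their simulations that,
even at half filling, the sublattice densities counted from $1/2$ follow the
pattern $(2m,-m',-m')$, called ${\cal B}$, or its particle-hole image
${\cal A}$. Zhang {\it et al.} \cite{Zhang} located the solid-supersolid
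boundary using an effective model of mobile defects, and recent simulations
have addressed the excitations \cite{Zhu}. To our knowledge, the existence of
the phase has not been proved at any point of the phase diagram. The classic
proofs of condensation for hardcore lattice bosons \cite{KLS,ALSSY} use
reflection positivity at half filling on hypercubic lattices, and do not apply
here.

We prove that the supersolids ${\cal A}$ and ${\cal B}$ exist. Let $n$ be the
mean density, $n^{(a)}$ the mean density on sublattice $a$, and
\[
n_0=N^{-2}\sum_{i,j}\av{\hat b_i^\dagger\hat b_j},\qquad
S({\bf Q})=N^{-2}\Big\langle\Big|\sum_j\hat n_je^{i{\bf Qr}_j}\Big|^2
\Big\rangle,\qquad {\bf Q}=(4\pi/3,0).
\]

\medskip\noindent{\bf Theorem.} {\it There are constants $\nu_0,c,C>0$ with the
following property. Let $\mu=3V-(3-\nu)t$ with $(t/V)^{1/5}\le\nu\le\nu_0$.
For $L\ge L_0(\nu)$, every ground state of (\ref{H}) satisfies
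\begin{gather}
n^{(1)}=1-o(1),\qquad n^{(2)}=n^{(3)}=o(1),\qquad S({\bf Q})\ge 1/9-o(1),
\label{solid}\\
c\,\nu\ln(1/\nu)\le n-1/3\le C\,\nu\ln(1/\nu),\label{dens}\\
n_0\ge c\,\nu\ln(1/\nu).\label{bec}
\end{gather}
Here $o(1)$ tends to zero with $\nu$, uniformly in $V$ and $L$.}
\medskip

This is phase ${\cal B}$. Exchanging particles and holes, also in the boundary
condition, gives phase ${\cal A}$ at $\mu=3V+(3-\nu)t$. Thus for every small
$t/V$ each phase occupies an interval of $\mu$. The theorem does not reach half
filling, and it says nothing about positive temperature.

The closest rigorous work is the recent proof of condensation in the dilute
three-dimensional hard-sphere gas \cite{OAI}. It freezes all but a small group
of trajectories, shifts particles along a random route which detours around bad
cells, and bounds the second moment of the averaged likelihood. Our proof uses
the same general strategy, whose averaging over paths comes from
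Refs.~\cite{BPP,PS,Abbe,GS}. Two further steps are needed here. First, the
crystal is itself dynamical, so we must prove that it survives and that the
defects remain a dilute gas. Second, routes in a plane intersect too often. We
use closed loops in space-time instead, after extracting from the worldlines an
exact model of integer currents on $\mathbb Z^3$.

From now on $t=1$, so that $V\ge\nu^{-5}$. By the Perron-Frobenius theorem, the
lowest state at each particle number is unique and positive. All observables in
the theorem conserve the particle number, so it suffices to treat one such
ground state $\Psi\ge0$, of energy $E_0$. Inversion symmetry gives
$n^{(2)}=n^{(3)}$. We set
\[
\xi=a_0\nu^{-1/2},\qquad \ell=\ln\xi ,
\]
where the absolute constant $a_0$ is fixed in (III) below. Constants $c,C$
never depend on $\nu,V,L$, and $\nu$ is taken small after all constants have
been chosen.

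We begin with the geometry of a configuration $\eta$. If $k$ is the number of
particles on an elementary triangle, the diagonal part of $H$ is, up to a
constant,
\[
U(\eta)=\sum_\triangle\Big[\frac V4(k-1)(k-2)+\frac{3-\nu}6(k-1)\Big].
\]
A triangle with $k\ne1$ is a {\it defect}, and it is {\it hard} if $k=0$ or
$3$. Triangles are located at their centers. We write $\cN(Y)$ and $D(Y)$ for
the numbers of defects and of hard defects in a region $Y$. Two triangles with
$k=1$ that share an edge have their particles on the same sublattice. A
connected region without defects is therefore in one of the three crystals.

Link defects at distance at most $R=20$, and call the connected components
{\it clusters}. An {\it interstitial} is an extra particle in one of the
crystals. It makes six defects and moves on the honeycomb lattice of empty
sites. Let $\HH$ be the disjoint union of the three honeycombs. An interstitial
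is {\it free} if its six defects form a cluster. All other clusters, and their
defects, are {\it crowded}. A hop in $\Lambda$ is {\it soft} if none of the ten
triangles touching its bond is hard before or after it. It is {\it free} if it
moves a free interstitial and leaves it free.

Inspection of the ten triangles shows that a soft hop starts from one of two
kinds of occupied site. A P-site has exactly three occupied neighbors, at
$120^\circ$, and hops into a gap between them. An H-site has exactly two, at
$120^\circ$, and hops at $120^\circ$ to both. For a bond $ij$ with both ends
occupied, call the two neighbors of $j$ at $120^\circ$ from $i$ the
{\it flanks} of $j$. A soft hop of a P-site $i$ into a gap next to $j$ requires
the flank of $j$ on that side to be empty.

Let each available soft hop give a charge $1/2$ to each of two occupied bonds:
those bordering the gap, or the two bonds of the H-site. The site $j$ can
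charge $ij$ only if one of its flanks is occupied, whereas $i$ gives it charge
1 only if both are empty. So no bond receives more than 1. Let $w\ge0$ be the
sum of $1-{\rm charge}$ over occupied bonds. There are
$\sum_\triangle k(k-1)/4$ occupied bonds, so a cluster $\cK$ with $s(\cK)$
soft hops obeys
\begin{equation}
U(\cK)\ge s(\cK)+w(\cK)+\tfrac13VD(\cK)-\nu\cN(\cK).
\label{count}
\end{equation}

For a normalized wave function $\psi\ge0$, define the local energy
\[
h(Y)=\av{w(Y)+VD(Y)}_\psi
+\sum_{{\rm soft}\ \eta\to\eta'\ {\rm in}\ Y}(\psi-\psi')^2 ,
\]
where $\psi=\psi(\eta)$ and $\psi'=\psi(\eta')$. For $\varrho\ge2R$, call a
defect {\it $\varrho$-lonely} if the only defects within distance $\varrho$ of
it belong to one interstitial, which has three soft hops.

\medskip\noindent(I) {\it The mean number of defects in $Y$ that are not
$\varrho$-lonely is at most $C_\varrho h(Y')$, where $Y'$ is the
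$C_\varrho$-neighborhood of $Y$.}
\medskip

We show that a bounded number of soft hops near such a defect leads to a hard
defect or to a bond of charge less than 1. Suppose that it does not.

A P-site $i$ has all its flanks occupied, so no neighbor gives one of its bonds
charge 1. It therefore charges all three bonds, and has at least two hops. If
it has exactly two, it gives $1/2$ to a bond $ij$ and 1 to a bond $ij'$. The
site $j$ has an empty flank and supplies the missing $1/2$, so it is an H-site.
After $j$ hops, $i$ is an H-site and the flanks of $j'$ are still empty. Then
$ij'$ has charge at most $1/2$, a contradiction. So every P-site has three hops
and charges its bonds fully.

Any other occupied bond $ij$ joins two H-sites that can both hop, and so does
the second bond $jj'$ of $j$. After $i$ hops, $j$ has one occupied neighbor and
$j'$ is still an H-site. Then $jj'$ has charge at most $1/2$, again a
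contradiction.

Hence every nearby defect contains exactly one P-site, and deleting the P-sites
leaves a crystal. The configuration consists locally of interstitials with
three hops each, and it remains so as they move. Since our defect is not
lonely, we can move one interstitial toward a second. A hop must be blocked
before two of them become adjacent, which is the final contradiction.

Along the resulting sequence $\eta_0,\dots,\eta_k$ we have
$\psi(\eta_0)^2\le C\psi(\eta_k)^2+C\sum_i[\psi(\eta_i)-\psi(\eta_{i+1})]^2$.
Each term on the right is used boundedly often, and (I) follows.

A consequence is a lattice version of the lower bounds of Dyson and of Lieb and
Yngvason \cite{Dyson,LY}. Take a square of side $r$, a honeycomb, and a
configuration $\zeta$ with a defect in the square. Let $f(x)=\psi(\zeta+x)$ if
the particle added at $x$ is a free interstitial, and $f(x)=0$ otherwise. The
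function $f$ vanishes near that defect, and effective resistances in the square
are at most $C\ln r$. Thus $\sum f^2\le Cr^2\ln r\sum(\nabla f)^2$ on a
slightly enlarged square. Sum over $\zeta$. Edges between free positions are
terms of $h$. Edges with only one free end, and crowded defects, are controlled
by (I). So the mean number of defects in the square is at most
$6+Cr^2(\ln r)h$. Taking $r^2=\xi^2/(a\ell)$ with a fixed $a\ge1$ gives
\begin{equation}
\nu\av{\cN(Y)}\le \frac Ca\,h(Y^+)+Ca\,\nu\ell\,\frac{|Y^+|}{\xi^2},
\label{dyson}
\end{equation}
where $Y^+$ is the $\xi$-neighborhood of $Y$.

The next inequality bounds the local energy relative to the exact $E_0$.

\medskip\noindent(II) {\it Let $Y$ be the union of the discs of radius $400\xi$
about the points of a finite set $\cS$ in the plane. For each fixed $a\ge1$ and
all normalized $\psi\ge0$,}
\begin{equation}
\av{H-E_0}_\psi\ge c\,h(Y)+a\nu\av{\cN(Y)}_\psi-C_a\nu\ell\,|\cS| .
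\label{master}
\end{equation}

We make trial states by erasing clusters, as in a Peierls argument. Thicken a
cluster by discs of radius $R/2$. Each component of the complement has a
connected boundary, along which the configuration is a single crystal.
Translate the content of each bounded component by zero or one lattice step, so
that its crystal matches the exterior one, and fill the rest with that crystal.

This removes the cluster and only translates the others. They do not merge,
since those in different components were at least $\sqrt3R$ apart. Convexity of
$\Lambda$ preserves the boundary condition. For a given cluster, including its
occupation numbers, the map is injective, and it sends hops that leave the
cluster intact to hops. A family $\alpha$ of clusters is erased from the inside
out.

Choose a level $r$ uniformly in $(0,1)$, and then a family $\alpha$ with some
probability $p_r(\alpha|\eta)$. For each $(r,\alpha)$, give the erased
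configuration the amplitude $\psi(\eta)\sqrt{p_r(\alpha|\eta)}$. Applying the
variational principle to each of these states and summing gives a discrete
analog of the IMS localization formula \cite{IMS}:
\[
\av{H-E_0}\ge\Big\langle\sum_\cK q(\cK)U(\cK)\Big\rangle
-\sum_{\eta\to\eta'}g\,\psi\psi',\qquad
g=1-\int_0^1\!dr\sum_\alpha\sqrt{p_r(\alpha|\eta)p_r(\alpha|\eta')}.
\]
Here $q(\cK)$ is the probability of erasing $\cK$. For a soft hop, let $q$
refer to the cluster of the moving particle. That cluster changes, so
$g\ge1-\sqrt{1-q}\ge q/2$. Equation (\ref{count}) now gives
$\av{H-E_0}\ge\cG-{\cal E}$, with
\begin{align*}
\cG&=\Big\langle\sum_\cK q(\cK)\big[w(\cK)+\tfrac13VD(\cK)\big]\Big\rangle
+\frac12\sum_{\rm soft}g\,(\psi-\psi')^2,\\
{\cal E}&=\nu\Big\langle\sum_\cK q(\cK)\cN(\cK)\Big\rangle
+\sum_{\rm soft}(g-q)\psi^2+\sum_{\rm not\ soft}g\,\psi\psi'.
\end{align*}

To define $p_r$, let $Y$ be any bounded region, $d$ the distance to it, and
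$h_\partial=h(\{0<d\le7\xi\})$. Take $0\le\chi\le1$ with $\chi=0$ for
$d\le2\xi$, $\chi=1$ for $d\ge3\xi$, and $|\nabla^2\chi|\le C/\xi^2$. Crowded
defects with $\xi\le d\le4\xi$ are called {\it seeds}. A step between adjacent
triangles costs its length. A step between linked crowded defects, both with
$d\ge\xi$, costs nothing. For a large constant $R_1$, set
\[
\theta_\eta(\triangle)=\exp[-(\text{least cost from a seed to }\triangle)/R_1],
\]
with $\theta_\eta=0$ if there are no seeds. We erase every crowded cluster that
reaches $d\le4\xi$, and every cluster on which $\theta_\eta>r$ somewhere. Each
remaining free interstitial, at $x$, is erased independently with probability
$1-\chi(x)^2$. Then $\cG\ge c\,h(Y)$. The hops contribute to ${\cal E}$ as
follows.

(a) For soft hops with $d\le3\xi/2$ we have $q=1$, and there is no error.

(b) For a free hop $x\to x'$ we have $\theta_\eta=\theta_{\eta'}$. Let $\theta$
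and $\theta'$ be its maxima on the interstitial before and after the hop. Then
\[
g-q\le(1-\theta)\chi(x)[\chi(x)-\chi(x')]+|\theta-\theta'|.
\]
The three honeycomb vectors add up to zero. A $2R$-lonely interstitial
therefore contributes at most $C\theta/R_1$, plus $C/\xi^2$ if $d\le4\xi$.

(c) The other soft hops with $3\xi/2<d<5\xi$ contribute at most $Ch_\partial$,
by (I).

(d) A hop with $d\ge5\xi$ leaves the seeds unchanged. It changes step costs
only inside the disc of radius $5R$ around it. The maximum $\theta^*$ of
$\theta$ on this disc is the same before and after the hop, as one sees by
stopping an optimal path when it first enters the disc. For $r>\theta^*$ the
erased families have the same law. Thus $g\le\theta^*$, and for a soft hop
$g-q\le C\theta/R_1$.

(e) If a hop is not soft, one of its configurations, say $\eta'$, has a hard
defect there. We use
\begin{equation}
2\psi\psi'\le V^{-1/2}\psi^2+V^{1/2}\psi'^2 ,
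\label{hard}
\end{equation}
together with $g\le\theta^*$ when $d\ge5\xi$.

Let $\Theta$ be the mean sum of $\theta$ over all triangles. Let
$\Theta_{\rm def}$, $\Theta_{\rm cr}$ and $\Theta_\varrho$ be the mean sums
over those defects with $d\ge\xi$ that are, respectively, arbitrary, crowded,
and not $\varrho$-lonely. For $\nu\le1/R_1$ we have shown that
\[
{\cal E}\le Ch_\partial+C\nu\av{\cN(d\le7\xi)}+\frac{C}{R_1}\Theta_{\rm def}
+CV^{-1/2}\big(|\{d\le7\xi\}|+\Theta+\cG\big).
\]

Follow an optimal path $\triangle_i$ from a seed to $\triangle$. The quantity
$\theta(\triangle_i)e^{-|\triangle-\triangle_i|/R_1}$ does not increase at a
paid step, and it grows by at most a factor $e^{R/R_1}$ at an unpaid one.
Adding the increments, summing over $\triangle$, and using (I) for the seeds
gives the first of the bounds
\[
\Theta\le CR_1^2h_\partial+CR_1\Theta_{\rm cr},\quad
\Theta_{\rm def}\le\Theta_\varrho+C\varrho^{-2}\Theta,\quad
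\Theta_\varrho\le C_\varrho(\cG+h_\partial),\quad
\Theta_{\rm cr}\le C(\cG+h_\partial).
\]
The second holds for $R_1\ge\varrho$, because lonely interstitials are at least
$\varrho/2$ apart. The third repeats the proof of (I) with weights. Indeed, for
$d\ge5\xi$ each nearby hop changes $\theta$ by at most a factor $e^{C/R_1}$,
while $q\ge\theta$ and $g\ge q/2$. The fourth is its case $\varrho=2R$.

These constants do not depend on $R_1$. The coefficient of $\cG$ in the bound
on ${\cal E}$ is therefore at most $C_\varrho/R_1+C\varrho^{-2}+o(1)$. It is
below $1/2$ if we choose first $\varrho$ and then $R_1$ large. Hence
\[
\av{H-E_0}\ge c\,h(Y)-Ch_\partial-C\nu\av{\cN(d\le7\xi)}
-CV^{-1/2}|\{d\le7\xi\}| .
\]

We remove $h_\partial$ by hole filling \cite{Widman}. Apply the last inequality
to the unions $Y_k$ of the discs of radius $(401+7k)\xi$ about $\cS$, for which
$h_\partial=h(Y_{k+1})-h(Y_k)$. Average with weights $(1-b)b^k$, where $b<1$ is
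so close to 1 that $C(1/b-1)\le c/2$. The $h$ terms leave a positive multiple
of $\sum_kb^kh(Y_k)$. Half of it absorbs the $\cN$ terms through (\ref{dyson}),
at a cost $C\nu\ell|\cS|$, since $|Y_k|\le C(k+1)^2\xi^2|\cS|$. The last term
is smaller, as $V^{-1/2}\xi^2\le\nu$. One more use of (\ref{dyson}) gives
(\ref{master}).

We shall often use the following fact. In a disc of radius of order $\xi$ with
$O(\ell)$ defects, chains of touching defects have diameter $O(\ell)$, and one
can walk around them. All points farther than $C\ell$ from the defects and from
the rim thus lie in one {\it dominant} crystal. A single hop cannot change it.

\medskip\noindent(III) {\it Consider disjoint discs of radius $\xi$ in
$\Lambda$. If $\psi\ge0$ is supported on configurations with no hard defect and
at most $\ell$ defects in each disc, then $\av{H-E_0}_\psi\ge c\nu\ell$ per
disc.}
\medskip

We add particles in a nearest-neighbor Jastrow orbital \cite{Dyson,LY},
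normalized for each configuration as in Ref.~\cite{OAI}. Suppose that a disc
has at most $2\ell$ defects, none of them hard. On the honeycomb of its
dominant crystal, take a normalized $\phi_\eta(x)\propto\chi_0(x)J(x)$. Here
$\chi_0$ is a smooth bump of radius $\xi/2$. The factor $J$ is 0 within
$\xi^{1/4}$ of the nearest defect, 1 beyond $\xi^{1/2}$, and linear in the
logarithm of the distance in between.

Each defect adds at most $C/\ell$ to $\sum(\nabla J)^2$, so
$\sum(\nabla\phi_\eta)^2\le C/\xi^2$. Likewise, each of the $O(\ell)$ hops
within the support of $\psi$ that affect $\phi_\eta$ gives
$\|\phi_\eta-\phi_{\eta'}\|^2\le C/(\ell\xi^2)$. Define
$\tilde\psi(\zeta)^2=\sum_{\eta+x=\zeta}\psi(\eta)^2\phi_\eta(x)^2$. The
Cauchy-Schwarz inequality, applied to each hopping term, gives
\[
\av H_{\tilde\psi}\le\av H_\psi+(3-\nu)-3+C/\xi^2\le\av H_\psi-\nu/2
\]
if $a_0$ is large. This can be repeated $\lfloor\ell/6\rfloor$ times in each
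disc, and the energy never falls below $E_0$. This proves (III).

We now pass to worldlines. Under the stationary path measure $\PP$, a path
$\omega$ on $[s,s']$ has weight
$\Psi(\omega_s)\Psi(\omega_{s'})\exp[-\int(U-E_0)]$ with respect to Lebesgue
measure on its hopping times. The law of $\omega_0$ is $\Psi^2$. Inserting a
time-dependent potential, and factors on hops, replaces $E_0-H$ by another
generator. The resulting expectation is at most the exponential of the time
integral of the top eigenvalue of the symmetrized generator. That eigenvalue is
attained at some $\psi\ge0$, so (II) and (III) apply to it.

Set $T=\epsilon/\nu$ and $\tau=\delta T$, where $\epsilon$ and $\delta$ are
small constants and $1/\delta$ is an integer. Until the end of the proof of
(VI), constants $C$ do not depend on $\epsilon$ or $\delta$. Divide each half
step $\tau/2$ into equal {\it short intervals} of length $s_0\asymp\xi^{1/2}$.

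Let $u_1,u_2,u_3$ be unit vectors at $120^\circ$. To $v\in\mathbb Z^3$, in the
{\it layer} $k=v_1+v_2+v_3$, we assign a {\it cell}. It is the disc of radius
$80\xi$ about $z_v=100\xi\sum_iv_iu_i$, during the time $[k\tau,(k+1)\tau]$.
Cells of one layer are more than $13\xi$ apart. Cells of consecutive layers
touch exactly when they are neighbors in $\mathbb Z^3$. An edge $e=(v,v')$,
directed upward in time, has a contact time $s_e$ and a center
$z_e=(z_v+z_{v'})/2$. Its {\it window} is $[s_e-T,s_e+T]$, and $B_a$ denotes
the disc of radius $a\xi$ about $z_e$.

Call a family of events $A_e$ {\it rare} if, for every $p>0$ and all
sufficiently small $\nu$,
\begin{equation}
\PP\Big(\bigcap_{e\in\cS}A_e\Big)\le p^{|\cS|}\quad\text{for all finite }\cS .
\label{rare}
\end{equation}
Finite unions of rare families are rare. It suffices to check (\ref{rare}) when
the edges in $\cS$ are farther apart than any fixed distance. We can therefore
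assume that their space-time regions are disjoint, and we quote bounds per edge.

\medskip\noindent(IV) {\it Outside a rare event, the following hold during the
window of $e$.

(i) $B_{290}$ contains no hard defect and at most $C\epsilon\ell$ hops that are
not free. It never contains more than $C\epsilon\ell$ crowded defects, and
these occur in at most $C\epsilon\ell$ short intervals.

(ii) $\cN(B_{250})\le C_1\ell$ at all times, with $C_1$ an absolute constant.

(iii) Each short interval contains at most $\xi$ hops in $B_{200}$.

(iv) If $B_1\subset\Lambda$, then $\cN(B_2)\ge\ell/2$ at the start of the
window.}
\medskip

Within $B_{300}$, let $\cN_{\rm cr}$ count crowded defects, $J_1$ the soft hops
that are not free, and $J_2$ the hops that are not soft. Consider
\[
X=\int(c\,\cN_{\rm cr}+cVD+\nu\cN)\,ds+cJ_1+\ell J_2 .
\]
A hop counted by $J_1$ has a crowded defect in one of its configurations, say
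$\eta'$, and $\psi\psi'\le2\psi'^2+(\psi-\psi')^2$. A hop counted by $J_2$
carries the factor $\xi$, and we use (\ref{hard}) with $\xi^3V^{-1/2}\le C\nu$.
For small $c$, (I) and (II) then give $\EE e^X\le e^{C\epsilon\ell}$ per edge.
So $X\le2C\epsilon\ell$ outside a rare event.

For small $\epsilon$ this forces $J_2=0$. A hard defect would then last through
the window, which the bound on $X$ excludes. Since $\int\cN_{\rm cr}<s_0$, each
short interval has a moment without crowded defects. Only hops that are not
free can create them, boundedly many at a time. This proves (i).

Next let $F=\sum_\triangle f(\triangle)(k-1)$, where $0\le f\le1$ is supported
in $B_{280}$ and has Lipschitz constant $C/\xi$. A hop changes $F$ by
$O(1/\xi)$. Give each hop up to time $s$ the factor $e^{\pm24\Delta F}$, whose
symmetrization is $1+O(\nu)$. By (II) and (\ref{hard}) this costs at most
$e^{C\epsilon\ell}\le\xi$. To sum over hopping times $s$, insert the local
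hopping operator, of norm at most $C\xi^2$, and integrate over $s$. The
probability that $F$ ever moves by $\ell/4$ from its initial value is thus at
most $C\xi^2T\cdot\xi\cdot\xi^{-6}\le C/\xi$ per edge.

The bound on $X$ gives one time with $\cN(B_{300})\le C\ell$, and (ii) follows
with $f=1$ on $B_{250}$. By (III), the probability that $B_1$ has no hard defect
and at most $\ell$ defects throughout is at most $e^{-c\epsilon\ell}$ per edge.
Taking $f=1$ on $B_1$ and $f=0$ outside $B_2$ gives (iv). Finally, in
configurations obeying (i) and (ii) only $C\ell$ hops are available in
$B_{200}$. A factor $e$ on each during a short interval costs at most
$e^{C\ell s_0}\le e^{\xi/2}$. A union bound over the intervals gives (iii).

Free interstitials can be compared with independent random walks. Let $P_x$ be
the law of the walk on $\HH$ with rate 1 per edge, and $p_s(x,y)$ its kernel. A
{\it segment} is the path $\sigma$ of an interstitial that remains free during
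some time interval.

\medskip\noindent(V) {\it Fix intervals $I_1,\dots,I_k$ of length at most $2T$,
and a disc for each. Sum over segments $\sigma_i$ on $I_i$ that do not overlap
as pieces of worldline, with both ends in the $i$-th disc, and such that this
disc has at most $C_1\ell$ defects at both ends of $I_i$. Let $\omega^\circ$ be
the path with all $k$ segments removed. If $f_i\ge0$ and
$\int_{x\to y}f_i(\sigma,\omega^\circ)P_x(d\sigma)\le K_i(x,y)$ for all
$\omega^\circ$, then}
\begin{equation}
\EE\sum_{\sigma_1,\dots,\sigma_k}\prod_if_i(\sigma_i,\omega^\circ)
\le\prod_i2C_1\ell\,\|K_i\| .
\label{remove}
\end{equation}

Indeed, a segment multiplies the weight of $\omega^\circ$ by exactly
$e^{\nu|I|}P_x(d\sigma)$, and $e^{\nu|I|}\le2$. Integrate over the segments,
dropping their avoidance constraints. What is left is a matrix element in
$\Psi$ of a product of three kinds of operators. The first are the contractions
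$e^{-s(H-E_0)}$. The second remove a free interstitial from a disc with at most
$C_1\ell$ defects and store its position in an auxiliary register, or do the
reverse. They have norm at most $\sqrt{C_1\ell}$. The third are the $K_i$,
acting on the registers. This proves (\ref{remove}).

We use (V) in the following form. Give the segments in a window scores
$0\le f\le1$, where scored segments do not overlap. Suppose that the kernel
norms, summed over the intervals in use, are at most $b$, with
$\ell b\to\infty$. Then
\begin{equation}
\sum_\sigma f(\sigma)\le8C_1\ell\,b\quad\text{outside a rare event.}
\label{score}
\end{equation}
Otherwise the sum over ordered $k$-tuples of distinct segments is at least
$(4C_1\ell b)^k$. Together with (IV), this has probability at most $2^{-k}$ per
edge, and $k$ is arbitrary.

Say that a walk {\it meets} a defect if at some time one of its six triangles
is within $R$ of it. For defects moving during an interval, define their
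capacity by ${\rm cap}=\sum_{x\in\HH}P_x(\text{the walk meets them})$. For an
independent walk $\sigma$ of duration $s\ge2$,
\begin{equation}
\EE\,{\rm cap}(\sigma)\le Cs/\ln s .
\label{cap}
\end{equation}
To see this, run both walks up to time $2s$. Their mean contact time, summed
over $x$, is at most $Cs$. After a first contact it is at least $c\ln s$.

Call a path $\sigma$ of duration $\tau/2$ {\it thin} if
$P_x(\text{meet }\sigma)\le\ell^{-1/2}$ whenever $|x-\sigma(0)|\ge\xi/2\ell$. A
random walk is thin with probability $1-o(1)$. Indeed, before the time
$\xi^2/\ell^3$ either walk moves by $\xi/5\ell$ with probability $O(1/\ell)$.
The remaining time is covered by $O(\ln\ell)$ intervals $[s,2s]$. In each, the
meeting probability is at most $(C/s)\,{\rm cap}(\sigma|_{[s,2s]})$ for all
$x$, and this has mean $O(1/\ell)$. Markov's inequality gives the claim.

A segment spanning the time of a cell is {\it eligible} if it stays in the
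cell, its first half and its reversed second half are thin, and it is
{\it well separated} at both ends. The last condition means that its triangles
are at least $\xi/\ell$ from all other defects.

For $x\in\HH$ within $60\xi$ of $z_v$, let $G_x$ be the law of the random walk
bridge of duration $\tau/2$ from $x$ to a uniformly chosen site of the same
honeycomb within $10\xi$ of $z_v$. Given some moving defects, the bridge
{\it succeeds} if it is thin, stays in the cell, and meets none of them. We
call $x$ a {\it good entrance} if the success probability is at least $3/4$.
{\it Good exits} are defined by time reversal. Removing defects preserves
goodness. Since $\tau/\xi^2$ is fixed, the local central limit theorem gives
$G_x\le C_{\epsilon,\delta}P_x$.

\medskip\noindent(VI) {\it Let $B_{400}\subset\Lambda$. Outside a rare event,
(IV) holds and the edge $e=(v,v')$ has two more properties. At time $s_e$, all
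but $C\tau$ sites of $\HH$ in $B_{10}$ are good exits of $v$, good entrances of
$v'$, and well separated from the defects. Also, at least $\ell/20$ particles
have eligible segments in both cells, with entrances and exits that are good
relative to all the other defects.}
\medskip

We first bound the capacity of the defects in $B_{150}$, summed over the short
intervals of $[s_e-\tau,s_e+\tau]$. Counting measure is stationary for the
walk. A first meeting occurs at the start, at a jump of the walk, or at a hop
of the defects. So any short interval contributes at most $C(\ell s_0+\xi)$,
and those with crowded defects contribute $o(\tau)$ in total.

In the other intervals all defects belong to segments, each of capacity at most
$C\xi$. Use the score ${\rm cap}(\sigma)/C\xi$. By (\ref{cap}) and time
reversal, the row and column sums of its kernel are at most $Cs_0/(\ell\xi)$.
Equation (\ref{score}) shows that the total capacity is at most $C\tau$.

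On a short interval, the measure $\sum_xG_x$ has a density relative to
$\sum_uP_u$. At a path from $u$ to $u'$ this density is at most
\[
\frac C{\xi^2}\sum_{|z-x|\le70\xi}
\frac{p_s(x,u)\,p_{s'}(u',z)}{p_{\tau/2}(x,z)},\qquad s+s'=\tau/2-s_0 .
\]
Let $|u-u'|\le\xi^{3/4}$, and sum the numerator at fixed $z-x$. By the local
central limit theorem, this sum is at most an absolute constant times the
Gaussian that approximates the denominator. So the density is at most $C$.

With $G_x$-probability at least $9/10$, the bridge is thin, stays in the cell,
and moves by less than $\xi^{3/4}$ in each short interval. Here we use that
$\tau/\xi^2$ is small. By Markov's inequality, the success probability is at
least $4/5$ for all but $C\tau$ entrances, and likewise for exits. At each of
the times $s_e$ and $s_e\pm\tau$, call a site of $B_{10}$ {\it bad} if it is
among these exceptions or is not well separated from the defects. There are at
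most $C\tau$ bad sites, which proves the first property.

At the start of the window, $B_2$ contains at least $\ell/12-C\epsilon\ell$
free interstitials. Follow each one to the end of the window, or to the end of
the short interval in which its displacement first reaches $\xi$. By (iii) it
stays in $B_{10}$ as long as it is free, so by (i) at most $C\epsilon\ell$ of
them cease to be free.

For those that move by $\xi$, the row sums of the kernels add up to at most
$CT/\xi^2\le C\epsilon$. By translation invariance the column sums are at most
twice as large. So (\ref{score}) bounds their number by $C\epsilon\ell$. The
same argument bounds the number that fail to be thin on one of the four half
steps. The remaining particles are thin and stay in $B_4$.

Score such a particle by 1 if, at one of the three times, it lies in the bad
set of $\omega^\circ$ and that set has at most $C\tau$ sites. Since
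$p_s(x,y)\le Cs^{-1}e^{-|x-y|/\sqrt s}$ for $s\ge1$, the kernel over the whole
window is at most $C\tau T^{-2}e^{-|x-y|/\sqrt{2T}}$. Its norm is at most
$C\delta$.

Suppose that a positive multiple of $\ell$ of the particles fail separation or
goodness, and choose $k$ of them at random. One that fails separation has a
nearby defect. With probability $1-o(1)$ that defect is not removed, and the
particle scores 1. Now take one that is separated but has success probability
below $3/4$. Removing the other $k-1$ thin paths raises this probability by
$o(1)$, so it stays below $4/5$, and the particle scores 1 as well. Thus at
least half of the tuples contribute to (\ref{remove}), and the proof of
(\ref{score}) applies. At most $C\delta\ell$ particles are lost in this way.
Fixing $\epsilon$ and $\delta$ small proves (VI).

At this point we can prove (\ref{solid}) and (\ref{dens}). Property (ii) holds
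outside a rare event for all edges with $s_e=0$, including those near or beyond
the boundary. Neighboring discs that satisfy it have the same dominant crystal,
and far away this is crystal 1. A disc with another dominant crystal is
therefore surrounded by a circuit of discs violating (ii). There are at most
$C^k$ such circuits of length $k$, so (\ref{rare}) bounds the probability by
$o(1)$. In the remaining discs, all but $O(\ell^3)$ sites of $B_{200}$ agree
with crystal 1. This gives the sublattice densities, and Jensen's inequality
gives $S({\bf Q})$.

The number of particles in excess of the crystal is
$\sum_\triangle(k-1)/6=\cN/6+O(D)$. Equation (\ref{master}) for $\Psi$, with
$Y\supset\Lambda$, gives $\av{\cN}\le C\ell N/\xi^2$ and makes $\av D$
negligible. Property (iv) gives $\av{\cN}\ge c\ell N/\xi^2$. This proves
(\ref{dens}).

It remains to prove condensation. Let $\cV$ be the set of cells with
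$|z_v|\le L/2$ and layer index between $-L$ and $L$. In these cells we attach
three kinds of random labels to the path. They involve constants $M$, $M_1$ and
$M_2$, to be chosen in that order.

First we {\it tag} segments, layer by layer. An eligible segment that continues
a tagged one is tagged with probability $1/2$. The other eligible segments of a
cell are {\it fresh}. If there are at least $\ell/40$ of them, we tag $M_1$
chosen uniformly, and otherwise none. Given $\omega$, any segment is thus
tagged with probability at most
\begin{equation}
(40M_1/\ell)\,(1+1/2+1/4+\cdots)=80M_1/\ell .
\label{tag}
\end{equation}

The {\it background} is the path with the tagged segments removed, retaining
the first and last point of each tagged chain. Tagged segments are free and
well separated, so they do not affect the eligibility of other segments. The
background therefore determines the number of fresh segments in each cell, and
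which eligible continuations were left untagged. Conditionally on the
background, each tagged segment consequently has weight
$\frac12e^{\nu\tau}P_x(d\sigma)$. The only constraints are eligibility, mutual
avoidance, and matching of the ends.

Second, we split off a rank-one part of the propagator, as in the splitting of
Markov chains \cite{Numm}. Let $W_v(x,y)$ be the $P_x$-measure of paths to $y$
that stay in cell $v$, have thin halves, and do not meet the background. Let
$\HH_v$ be the honeycomb complementary to the sublattice most occupied by the
background at the start of the cell, with ties broken by a fixed rule.

Take a good entrance $x$ and a good exit $y$ in $\HH_v$, relative to the
background. Let $a(z)$ and $a'(z)$ be the success probabilities of their
bridges to a midpoint $z$. Both have mean at least $3/4$, and $aa'\ge a+a'-1$.
Hence
\[
C/\tau\ge W_v(x,y)\ge\sum_zp_{\tau/2}(x,z)\,a(z)a'(z)\,p_{\tau/2}(z,y)
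\ge\kappa/\xi^2
\]
for a constant $\kappa>0$. We {\it mark} each tagged segment with such ends,
independently, with probability $\kappa/[\xi^2W_v(x,y)]$. This is at least a
constant $\kappa'>0$. The weight of a marked segment is then
$\lambda=\kappa e^{\nu\tau}/2\xi^2$ times a probability law on paths from $x$
to $y$.

Third, we remove the interaction between tagged segments. Given the pairs of
marked ends in $v$, draw the marked paths independently from these laws. Let
$A_v$ be the probability that they meet neither each other nor the unmarked
tagged segments. By thinness and separation, a marked path meets a given one of
the others with probability at most $2\ell^{-1/2}(C/\tau)\xi^2/\kappa$. If $v$
has at most $M_2$ tagged segments, it follows that $A_v\ge1-\ell^{-1/4}$. We
then declare $v$ {\it open} with probability $(1-\ell^{-1/4})/A_v$. All other
cells are closed.

A point where a marked segment of $v$ joins a marked segment of $v'$ is an
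{\it active point} of $e=(v,v')$. It lies within $34\xi$ of $z_e$, while
different centers with the same time are at least $86\xi$ apart. Let $X_e$ be
the set of active points, and $j_e=|X_e|$.

Condition on the data $\cF$ consisting of the background, the unmarked tagged
segments, the set of open cells, and the $X_e$ on edges with a closed end. For
any other edge, let $\Omega_e$ be the set of possible active points. These are
the good exits of $v$ and good entrances of $v'$, in $\HH_v\cap\HH_{v'}$, at
which an added particle is an interstitial well separated from the defects
fixed by $\cF$. Let $Z_e(j)$ count the mutually well separated $j$-point
subsets of $\Omega_e$.

In an open cell with $n_v$ marked segments, each of the $n_v!$ pairings of
entrances with exits has weight exactly $(1-\ell^{-1/4})\lambda^{n_v}$. Thus,
given $\cF$ and $j$, the sets $X_e$ are independent and uniform. The law of $j$
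is
\begin{equation}
\pi(j)\propto\prod_{v\ {\rm open}}\lambda^{n_v}n_v!\ \prod_eZ_e(j_e).
\label{current}
\end{equation}
Here $n_v$ equals the sum of the incoming $j_e$ plus a number fixed by $\cF$,
and also the sum of the outgoing $j_e$ plus such a number. The only other
constraint is the limit $M_2$ on tagged segments. For $|\Omega_e|\ge\xi^2$ and
$j\le M_2$ we have
\begin{equation}
Z_e(j)=[1+o(1)]\,|\Omega_e|^j/j!\,.
\label{Z}
\end{equation}

Call a cell {\it $k$-safe} if it and its six neighbors are open, it has at most
$M_2-k$ tagged segments, and each of its six edges has $|\Omega_e|\ge\xi^2$ and
$j_e\ge M+k$.

\medskip\noindent(VII) {\it For any $M$ and $p>0$ there are $M_1,M_2$ such
that, for small $\nu$, the following holds. If $\cS$ is a set of cells at
distance at least 5 from the complement of $\cV$, the probability that none of
them is 10-safe is at most $p^{|\cS|}$.}
\medskip

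It suffices to prove such a bound for each cause of failure. Failure of (VI) is
rare. When (VI) holds, $\HH_v=\HH_{v'}$ belongs to the dominant crystal, and
$|\Omega_e|\ge\xi^2$.

Each cell $u$ starts at most $M_1$ tagged chains. Their lengths are dominated
by independent variables that equal $k$ with probability $2^{-k}$. A chain
reaches $\cS$ only if $k>{\rm dist}(u,\cS)$. The number $X$ of tagged segments
in $\cS$ therefore satisfies
\[
\EE e^{X/2}\le\prod_u\Big[1+\sum_{k>{\rm dist}(u,\cS)}(\sqrt e/2)^k\Big]^{M_1}
\le e^{CM_1|\cS|}.
\]
This controls cells with too many tagged segments once $M_2\gg M_1$. Any other
cell is closed with conditional probability at most $\ell^{-1/4}$,
independently of the others.

Finally, let $e=(v,v')$ satisfy (VI), and let the three cells below $v$ have at
most $M_2$ tagged segments each. Then at least $\ell/40$ of the particles in
(VI) are fresh in $v$, out of at most $C_1\ell$ fresh segments. Each one that
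is chosen gives an active point with probability at least $\kappa'^2/2$, by
independent trials. For large $M_1$, the probability of $j_e<M+10$ is therefore
as small as we wish, given $\omega$ and the earlier tags. These bounds multiply
over edges with distinct cells whose layers agree modulo 3. This proves (VII).

We now add a closed loop to $j$. Fix edges $e_1,e_2$ at time zero, at distance
at least 10 in $\mathbb Z^3$, with centers within $L/10$ of the origin. Let
$y_1,y_2$ be their upper ends, and $k_0=\lceil|y_2-y_1|\rceil$. We use a
version, pinned at both ends, of the unpredictable paths of
Refs.~\cite{BPP,HM}:
\[
y(s)=y_1+\frac s{k_0}(y_2-y_1)+\min(s,k_0-s)\frac{(1,1,1)}{\sqrt3}
+c\sum_{a\ge0}\sum_i2^{3a/4}\,U_{ai}\,\big(1-|2^{-a}s-i|\big)_+ .
\]
The sum includes only the tent functions supported in $[0,k_0]$. The $U_{ai}$
are independent and uniform in the unit disc orthogonal to $y_2-y_1$. For small
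$c$, the random term has Lipschitz constant at most $1/2$.

Let $\Gamma$ be a closed lattice path that goes up through $e_1$, follows $y$
in the layers $k\ge0$, goes down through $e_2$, and follows the mirror image of
$y$ in the layers $k<0$. It is chosen within a bounded distance of these
curves. For two independent copies,
\[
O(\Gamma,\Gamma')\equiv\sum_{u\in\Gamma,\,u'\in\Gamma'}e^{-|u-u'|}
\le C+C\sum_{s=0}^{k_0}e^{-c|y(s)-y'(s)|}.
\]

Fix $y'$, and condition on the tents that start before $s$. For $s'>s$ put
$k=\min(s'-s,k_0-s')$. If $k\ge2$, one of the remaining tents has
$k/4<2^a\le k/2$ and is at least $1/2$ at $s'$. The term $s'$ thus has
conditional mean at most $Ck^{-3/2}$, and the sum over $s'\ge s$ has bounded
conditional mean. Ordering the indices bounds the $k$-th moment of the full sum
by $k!\,C^k$. Hence there is an absolute constant $c_0>0$ such that
\begin{equation}
\EE\,e^{c_0O(\Gamma,\Gamma')}\le C\quad\text{for all }k_0 .
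\label{eit}
\end{equation}

Call a cell {\it blocked} if it is not 5-safe. Consider the $*$-connected
components of blocked cells that meet $\Gamma$, where $*$-neighbors differ by
at most 1 in each coordinate. We accept $(\Gamma,j)$ if none of them comes
within distance 6 of layer zero or of the complement of $\cV$. An offending
component that meets $\Gamma$ near parameter $s$ has at least
$\max[1,c\min(s,k_0-s)]$ cells. By (VII) with small $p$, the acceptance
probability is at least $1/2$.

We use Kesten's theorem in the form proved by Tim\'ar \cite{Timar}. For a
finite $*$-connected subset of $\mathbb Z^3$, consider its $*$-neighbors that
can be joined to infinity by a lattice path avoiding it. The theorem says that
they form a connected subgraph of $\mathbb Z^3$. For an accepted pair we can
therefore lead each arc of $\Gamma$ around each component, from first entry to
last exit, and then erase loops. This gives a simple loop
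$\gamma=\gamma(\Gamma,j)$ of 5-safe cells, which crosses time zero only at
$e_1$ and $e_2$. We choose it by a rule that depends only on $\Gamma$ and on
these components.

Regard $\gamma$ as a unit current. Then $j+\gamma$ is allowed in
(\ref{current}). For fixed $\cF$, let $\tilde\pi$ be the law of $j+\gamma$,
restricted to accepted pairs and averaged over $\Gamma$.

\medskip\noindent(VIII) {\it For large $M$ and small $p$, we have
$\EE\sum_j\tilde\pi(j)^2/\pi(j)\le C$, uniformly in $e_1$, $e_2$ and $L$.}
\medskip

Expanding the square gives two paths $\Gamma,\Gamma'$ and two currents with the
same image. We can write these currents as $j+\gamma'$ and $j+\gamma$, where
\begin{equation}
\gamma=\gamma(\Gamma,j+\gamma'),\qquad\gamma'=\gamma(\Gamma',j+\gamma).
\label{fixed}
\end{equation}
The safety margins ensure that $j$ is allowed as well. A simple loop changes
each $j_e$ and each $n_v$ by at most 1. By (\ref{current}) and (\ref{Z}),
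\begin{equation}
\frac{\pi(j+\gamma)\,\pi(j+\gamma')}{\pi(j+\gamma+\gamma')}
\le\pi(j)\,e^{C|\gamma\cap\gamma'|/M}.
\label{ratio}
\end{equation}
Indeed, a factor changed by only one loop cancels exactly. A factor changed by
both leaves a ratio of factorials equal to $1+O(1/M)$.

To count the solutions of (\ref{fixed}), take the cells that are not 10-safe
for $j$. They include all cells blocked for $j+\gamma$ or $j+\gamma'$. Connect
two of them if each coordinate differs by at most 2. Call a component
{\it shared} if it meets or is $*$-adjacent to both $\Gamma$ and $\Gamma'$, and
let $W$ be the total size of the shared components.

Adding $\gamma'$ changes the blocked set only inside components that meet
$\Gamma'$. Given $j$, the loop $\gamma$ is therefore determined by a subset of
the shared cells, and so is $\gamma'$. There are thus at most $4^W$ solutions.
Each has $|\gamma\cap\gamma'|\le|\Gamma\cap\Gamma'|+27W$.

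The factor $\pi(j)$ in (\ref{ratio}) restores the original joint law of $\cF$
and $j$, so (VII) applies. Summing over families of disjoint connected sets
$\cS$ that are adjacent to both paths, we get
\[
\EE\,C^W\le\exp\Big[\sum_\cS(Cp)^{|\cS|}\Big]\le e^{Cp\,O(\Gamma,\Gamma')}.
\]
In the last step, there are at most $C^k$ such sets of size $k$ near a given
$u\in\Gamma$, and one that also reaches $u'\in\Gamma'$ has $k\ge c|u-u'|$. The
quantity in (VIII) is hence at most $\EE\exp[C(p+1/M)O(\Gamma,\Gamma')]$, with
an absolute $C$. Equation (\ref{eit}) completes the proof, and fixes $M$ and
$p$.

H\"older's inequality now gives
\[
\frac12\le\EE\sum\tilde\pi\le\Big(\EE\sum\sqrt{\pi\tilde\pi}\Big)^{2/3}
\Big(\EE\sum\tilde\pi^2/\pi\Big)^{1/3},
\]
so $\EE\sum\sqrt{\pi\tilde\pi}\ge c$. This overlap can only increase when we
keep just the currents $j^0$ at time zero, whose law we call $\pi_0$. On these
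currents every loop acts by the same shift $\Delta$, which adds 1 at $e_1$ and
subtracts 1 at $e_2$. Therefore
\begin{equation}
\EE\sum_{j^0}\sqrt{\pi_0(j^0)\,\pi_0(j^0+\Delta)}\ge c ,
\label{overlap}
\end{equation}
where we include only those $\cF$ for which both edges have open ends and
$|\Omega_{e_1}|,|\Omega_{e_2}|\ge\xi^2$.

The configuration $\omega_0$ consists of a part fixed by $\cF$ and of the
uniform sets $X_e$. Let $a_\cF(\eta,y)$ be the conditional probability that
$\omega_0=\eta$ and $y$ is active. Let $x$ and $y$ run over the sites within
$34\xi$ of $z_{e_1}$ and $z_{e_2}$, and put $\eta'=\eta+x-y$. In the sum
$\sum_{\eta,x,y}\sqrt{a_\cF(\eta,y)a_\cF(\eta',x)}$, each term of
(\ref{overlap}) appears with the factor
\[
(j_{e_1}+1)\sqrt{\frac{Z_{e_1}(j_{e_1}+1)}{Z_{e_1}(j_{e_1})}}\;
j_{e_2}\sqrt{\frac{Z_{e_2}(j_{e_2})}{Z_{e_2}(j_{e_2}-1)}}\ \ge\ \frac{\xi^2}2 .
\]
On the other hand, (\ref{tag}) gives
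$\EE\,a_\cF(\eta,y)\le(80M_1/\ell)\Psi(\eta)^2$. The Cauchy-Schwarz inequality
for the average over $\cF$ then yields
\[
\sum_{x,y}\av{\hat b_x^\dagger\hat b_y}
=\sum_{\eta,x,y}\Psi(\eta)\Psi(\eta')\ge c\,\ell\,\xi^2 .
\]
There are at least $c(L/\xi)^4$ pairs $e_1,e_2$. They involve disjoint sets of
pairs $x,y$, and all other $\av{\hat b_x^\dagger\hat b_y}$ are nonnegative.
Hence $n_0\ge c\ell/\xi^2$. This is (\ref{bec}), and the theorem is proved.

The proof shows why the direction of doping matters. When the $1/3$ solid is
doped toward lower density, domain walls gain more kinetic energy than isolated
defects, and simulations find phase separation \cite{WT}. For doping toward
half filling, Eq.~(\ref{count}) shows that no arrangement without hard defects
has more than three resonant hops per added particle. Statement (I) shows that
only isolated interstitials keep all three as they move. Walls and droplets
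therefore cost energy, and the added particles form a dilute repulsive gas.
Near half filling this gas is no longer dilute. The direct
${\cal A}$--${\cal B}$ transition at $\mu=3V$ and the finite-temperature
transitions found in Ref.~\cite{BP} remain without proof.

\end{document}
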